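\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ext}{{\wedge^2}}

\begin{document}

\title{Elliptic beta integrals of Kutasov--Schwimmer type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multiple elliptic beta integrals on the root systems $A_n$ and $C_n$ are extended to transformations between integrals of different dimensions. The number of parameters is arbitrary, and the coupling parameter obeys $t^{k+1}=pq$. This proves the equality of superconformal indices for the Kutasov--Schwimmer duality, conjectured by Dolan and Osborn, for all ranks, all $k$, independent bases $p,q$, and two or more flavors. Its seven analogs with one tensor field or one tensor flavor, conjectured by Spiridonov and Vartanov for the unitary, symplectic and orthogonal groups, are proved as well. No known integration formula is used in the proof.
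\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Euler beta integral has two classical extensions to several variables. In Selberg's integral the interaction between the variables has a free exponent, but there are few other parameters. In Dixon's integral the interaction is fixed and the number of parameters is arbitrary, and the evaluation becomes a transformation that changes the dimension. Both have elliptic analogs. This paper establishes transformations of Dixon's kind for elliptic integrals with an interaction of Selberg's kind.

For $0<|p|,|q|<1$ we put $(z;p,q)_\infty=\prod_{i,j\ge0}(1-zp^iq^j)$ and
$$
\Gamma(z)=\frac{(pq/z;p,q)_\infty}{(z;p,q)_\infty},\qquad
\theta(z)=(z;q)_\infty(q/z;q)_\infty,\qquad
\kappa=(p;p)_\infty(q;q)_\infty .
$$
Several arguments, or signs $\pm$ in exponents, denote products, and $a/bc$ means $a/(bc)$. We need the standard relations
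\begin{gather*}
\Gamma(z,pq/z)=1,\qquad \Gamma(pz)=\theta(z)\Gamma(z),\qquad
\lim_{z\to1}(1-z)\Gamma(z)=\kappa^{-1},\\
\theta(z)=\theta(q/z)=-z\theta(qz)=-z\theta(1/z).
\end{gather*}
The function $1/\Gamma(z^{\pm1})$ is holomorphic on $\C^*$ and has a double zero at $z=1$.

The elliptic beta integral \cite{spi:beta} was extended to the root system $C_n$ by van Diejen and Spiridonov \cite{ds1,ds2}. In \cite{spi:theta}, Spiridonov added a third $C_n$ integral, conjectured a type I integral on $A_n$, and deduced further $A_n$ integrals from the two type I formulas. One of them, \cite[Theorem 6]{spi:theta}, has the interaction $\Gamma(tz_iz_j,s/z_iz_j)$. Rains \cite{rai:trans} proved the type I formulas and extended them to transformations with arbitrarily many parameters.

Dolan and Osborn \cite{do} recognized Rains' transformations as equalities of superconformal indices of Seiberg dual theories. The Kutasov--Schwimmer duality \cite{ks} predicts a more general $A_n$ identity, depending on an integer $k$, which they checked in a limit of large rank. Spiridonov and Vartanov \cite[\S\S9, 10]{sv1}, \cite{sv2} wrote down this conjecture and its analogs for the dualities of \cite{int,ls,ils}. At finite rank we know of two general results. Benvenuti, Comi, Pasquetti and Sacchi \cite{bcps} derived the symplectic duality with an antisymmetric tensor from a chain of Seiberg-like dualities, which yields the corresponding integral identity. Huang, Ren and Wang \cite{hrw} proved the original Kutasov--Schwimmer identity for the pair $SU(k+1)$, $SU(k-1)$ with two flavors, and also on the locus $p=q^k$.

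We prove all eight identities with one tensor field or one tensor flavor (Theorems \ref{th:ad}--\ref{th:c} and \ref{th:o}). The case $\epsilon=0$ of Theorem \ref{th:c} is the identity of \cite{bcps}, for which only the proof is new. To our knowledge, the other seven were open in this generality.

The proof shows that the two sides have the same residues. By induction on the dimension, their difference then obeys a first order difference equation, and a Liouville argument makes it vanish. Several ingredients have earlier sources. The residue calculus goes back to \cite{ds1,rai:trans}, and the jump of an elliptic Cauchy transform was used in \cite{rai:iso}. Two incommensurate shifts were used to force constancy in \cite{spi:beta}. Our induction starts from a vanishing theorem, which plays the role of the vanishing hypothesis of \cite{ds2}. It is proved by Aomoto's method of total differences \cite{aom,in}, applied to a sum of the kind known as a $qq$-character \cite{nek,kp}. The passage to orthogonal groups by the duplication formula follows \cite{do,sv2}.

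\section{Transformations for the $A_n$ and $C_n$ root systems}\label{sec:results}

All integrals are taken over $|z_i|=1$ with the normalized invariant measure $d\mu$. They are defined first for parameters inside the unit disk and $|\zeta|=1$, and then by meromorphic continuation. The theorems are identities between meromorphic functions on the variety defined by the balancing condition. We write $t/\mathbf a=(t/a_1,t/a_2,\dots)$.

For $n\ge1$ let
$$
J_n(\zeta;\mathbf a,\mathbf b)=\frac{(\kappa\Gamma(t))^{n-1}}{n!}
\int_{z_1\cdots z_n=\zeta}\prod_{i\ne j}\frac{\Gamma(tz_i/z_j)}{\Gamma(z_i/z_j)}
\prod_{i=1}^n\prod_{r=1}^N\Gamma(a_rz_i,b_r/z_i)\,d\mu ,
$$
and let $J_n=0$ for $n\le0$.

\begin{theorem}\label{th:ad}
Let $k,n\ge1$, $N\ge2$, $m=kN-n$, $t^{k+1}=pq$ and $t^{2n}\prod_ra_rb_r=(pq)^N$. Then
$$
J_n(\zeta;\mathbf a,\mathbf b)=\prod_{c=0}^{k-1}\prod_{r,r'=1}^N\Gamma(t^ca_rb_{r'})\;
J_m(\zeta';t/\mathbf a,t/\mathbf b),\qquad
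\zeta'=\zeta\,t^{k(n-m-N)/2}\prod_ra_r^k .
$$
\end{theorem}

Next, fix $\epsilon_1,\epsilon_2\in\{0,1\}$, with the subscript read modulo 2. For $n\ge1$ let
\begin{multline*}
J'_n(\zeta;\mathbf a,\mathbf b)=\frac{\kappa^{n-1}}{n!}\int_{z_1\cdots z_n=\zeta}
\prod_{i<j}\frac{\Gamma(tz_iz_j,s/z_iz_j)}{\Gamma(z_i/z_j,z_j/z_i)}\\
\times\prod_{i=1}^n\Big(\Gamma(tz_i^2)^{\epsilon_1}\Gamma(sz_i^{-2})^{\epsilon_2}
\prod_{r=1}^{N_1}\Gamma(a_rz_i)\prod_{r=1}^{N_2}\Gamma(b_r/z_i)\Big)d\mu ,
\end{multline*}
and let $J'_n=0$ for $n\le0$.

\begin{theorem}\label{th:as}
Let $(ts)^{K+1}=pq$, where $K\ge0$, and $K$ is odd if $\epsilon_1\ne\epsilon_2$. Suppose that $n\ge1$, $N_1+N_2\ge4$, $N_1+8\epsilon_1=N_2+8\epsilon_2=N$, and
\begin{gather*}
n+m=(2K+1)(N-2)+2-4(K+1)(\epsilon_1+\epsilon_2),\\
\prod_ra_r\prod_rb_r=t^{(N_1+m-n)/2}s^{(N_2+m-n)/2}.
\end{gather*}
Put $\zeta'=\zeta\,t^{(n-m-N_1)/2}\prod_ra_r$. Then
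\begin{align*}
J'_n(\zeta;\mathbf a,\mathbf b)={}&J'_m(\zeta';t/\mathbf a,s/\mathbf b)
\prod_{c=0}^{K}\prod_{r,r'}\Gamma(t^cs^ca_rb_{r'})\\
&\times\prod_{c=0}^{K-1}\Big(\prod_{r<r'}\Gamma(t^cs^{c+1}a_ra_{r'})
\prod_r\Gamma(t^cs^{c+1}a_r^2)^{\epsilon_c}\Big)\\
&\times\prod_{c=0}^{K-1}\Big(\prod_{r<r'}\Gamma(t^{c+1}s^cb_rb_{r'})
\prod_r\Gamma(t^{c+1}s^cb_r^2)^{\epsilon_{c+1}}\Big).
\end{align*}
\end{theorem}

Finally, fix $\epsilon\in\{0,1\}$. For $n\ge0$ let
$$
J^C_n(\mathbf a)=\frac{(\kappa\Gamma(t))^n}{2^nn!}\int
\prod_{i<j}\frac{\Gamma(tz_i^{\pm1}z_j^{\pm1})}{\Gamma(z_i^{\pm1}z_j^{\pm1})}
\prod_{i=1}^n\frac{\Gamma(tz_i^{\pm2})^\epsilon\prod_{r=1}^{2N}\Gamma(a_rz_i^{\pm1})}
{\Gamma(z_i^{\pm2})}\,d\mu ,
$$
so that $J_0^C=1$, and let $J^C_n=0$ for $n<0$.

\begin{theorem}\label{th:c}
Let $k\ge1$, $N\ge2$ and $t^{k+1}=pq$. If $\epsilon=0$, let $n+m=k(N-2)$. If $\epsilon=1$, let $k$ be odd and $n+m=kN-2$. If $\prod_ra_r=t^{N+m-n}$, then
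$$
J^C_n(\mathbf a)=\prod_{c=0}^{k-1}\prod_{r<r'}\Gamma(t^ca_ra_{r'})
\prod_{\substack{0<c<k\\ c\ \mathrm{odd}}}\prod_r\Gamma(t^ca_r^2)^\epsilon\;J^C_m(t/\mathbf a).
$$
\end{theorem}

For $m=1$ in Theorems \ref{th:ad} and \ref{th:as}, and for $m=0$ in Theorem \ref{th:c}, the right-hand side is a product of gamma functions. These cases are elliptic beta integrals with arbitrarily many parameters.

For $k=1$ the factors containing $t$ cancel in $J_n$ and $J_n^C$, and we recover Rains' transformations. In particular, we recover the two type I formulas on which the multiple integrals of \cite{spi:theta} rest. For $N=3$ and $\epsilon_1=\epsilon_2=0$, the integral $J'_n$ is the one evaluated in \cite[Theorem 6]{spi:theta}. There $ts$ is free; here it is constrained, and $N$ is free.

\section{A common definition of the integrals}

We treat three cases at once by giving each variable a colour. Fix $k\ge1$ and a group $G$, a subset $X\subset G$ and integers $\nu,d$ as follows.
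$$
\begin{array}{l|c|c|c|c|c}
\text{case}&G&X&\text{colour of }t&\nu&d\\ \hline
(A)&\C^*\times\Z/4\Z&\text{colours }\pm1&0&1&0\\
(A'),\ k\text{ odd}&\C^*\times\Z/4\Z&\text{colours }\pm1&2&1&2k-2\\
(C)&\C^*&G&0&2&2k
\end{array}
$$
The two components of $g\in G$ are its \emph{value} and its \emph{colour}. In case $(C)$ every colour is 0. The bases $p,q$ have colour 0, and $t^{k+1}=pq$ in $G$. We set $\Gamma(g)=\theta(g)=1$ whenever the colour of $g$ is nonzero. For every $v\in X$,
\begin{equation}\label{count}
\nu d=4\,\#\{c:\ 0\le c<k,\ t^cv^2\text{ has colour }0\}.
\end{equation}

For $W=\sum n_gg$ in the group ring $\Z[G]$ we put
\begin{gather*}
\Gamma[W]=\prod\Gamma(g)^{n_g},\quad \theta[W]=\prod\theta(g)^{n_g},\quad
\overline W=\sum n_gg^{-1},\quad \psi W=\sum n_gg^2,\\
\ext W=\tfrac12(W^2-\psi W),\qquad S^2W=\tfrac12(W^2+\psi W).
\end{gather*}
Sums inside square brackets, and in the lists defined below, are formal. We use the elements $\delta=(1-p)(1-q)$, $P_l=1+t+\dots+t^{l-1}$ and $P=P_k$ of $\Z[G]$. The reflection formula $\Gamma[W+pq\overline W]=1$ gives
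\begin{equation}\label{refl}
\Gamma[tP]=1,\qquad \Gamma[t^2P_l\overline W+t^{k-l}P_lW]=1 .
\end{equation}
For $g$ of colour 0 we have $\Gamma[\delta g]=-1/g$ and $\Gamma[\delta^2g]=1$.

\begin{definition}
A \emph{list} consists of entries $a_1,a_2,\ldots\in X$ and an element $V\in\Z[X]$. It is written as $A=\sum a_r+\delta V$. Let $z_1,\dots,z_n$ be variables, of colour 1 in cases $(A)$ and $(A')$, and let $Z=\sum(z_i+z_i^{-1})$. We put
$$
I_n(A)=\frac{\kappa^n}{\nu^nn!}\int_{\T^n}\Delta(z;A)\,d\mu,\qquad
\Delta(z;A)=\Gamma[t\ext Z-S^2Z+n+AZ],
$$
with $I_0=1$ and $I_n=0$ for $n<0$.

Suppose that $A$ has $2N$ entries, with $N$ of each colour in cases $(A)$ and $(A')$. We put
$$
M_n(A)=\Gamma[P\ext A]\,I_m(t\overline A),\qquad m=kN-d-n,
$$
where $t\overline A$ is the list $\sum t/a_r+\delta t\overline V/pq$. Such a list is \emph{balanced for $n$} if $N\ge2$ and $\prod a_r=t^{N+m-n}$.
\end{definition}

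In the three cases $\Delta$ is, up to a constant, the integrand of $J_n$, of $J'_n$ with $s=t$ and $\epsilon_1=\epsilon_2=0$, and of $J_n^C$ with $\epsilon=0$. The term $\delta V$ multiplies it by a constant and, in the first two cases, by a power of $z_1\cdots z_n$.

\begin{theorem}\label{th:main}
In each of the three cases, $I_n(A)=M_n(A)$ for all $n\in\Z$ and all lists $A$ balanced for $n$.
\end{theorem}

All our identities are meromorphic in $(p,t)$ on the connected domain $0<|t|^{k+1}<|p|<1$ (see Appendix \ref{app:mer}). We therefore assume from now on that $p,q,t$ have positive values and that $\log p/\log q$ is irrational.

Let $\Lambda\subset G$ be the group generated by $t$ and $q$. It contains $p$. The value of an element of $\Lambda$ is $p^\alpha q^\beta$ with unique rational \emph{exponents} $\alpha,\beta$. Let $\Lambda_-$ be the set of elements with $\alpha,\beta\le0$, and let $\Lambda_+=t^2\Lambda_-^{-1}$. Both exponents are positive on $\Lambda_+$. The word ``generic'' means outside a countable union of hypersurfaces.

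\begin{lemma}\label{lem:poles}
The function $I_n(A)$ is meromorphic in the entries. Its poles lie on the hypersurfaces $a_ra_{r'}\in\Lambda_-$, where $r=r'$ is allowed. Off these hypersurfaces, $I_n(A+\ell\delta v)=O(C^{|\ell|})$ for $\ell\in\Z$, with locally uniform constants. There is no pole on $a_r^2=1$.
\end{lemma}

\begin{proof}
The first three claims follow from Lemma \ref{lem:mer}. The last concerns only case $(C)$. Keep the other entries inside the unit disk and let $a_r\to\pm1$ along $(-1,1)$. The double zero of $1/\Gamma(z_i^{\pm2})$ at $z_i=\pm1$ keeps the integrand bounded.
\end{proof}

The polar set of a meromorphic function has pure codimension one. Hence, to see that a function is holomorphic at a special point, it suffices to examine generic points of the candidate hypersurfaces through it. In practice we list the products $a_ra_{r'}$ that are constant on the locus under consideration.

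\section{Residue calculus}

\begin{lemma}\label{lem:flip}
For all $n\in\Z$,
\begin{multline}\label{flip}
I_n(a+A)=I_n(pa+qa+a^{-1}+A+\delta a)\\
+\Gamma[t-a^{-2}+(a+a^{-1})A]\,I_{n-1}(ta+t/a+pqa+A).
\end{multline}
\end{lemma}

\begin{proof}
Keep the entries of $A$ inside the unit disk. Move $a$ slightly across $\T$ at a non-real point, bending the contour, and then restore the contour to $\T$. The integral over $\T^n$ is the first term, since $pa+qa+\delta a=a+pqa$ and $\Gamma[(pqa+a^{-1})Z]=1$.

Each variable crosses $\nu$ poles, located at $z_i^{\pm1}=a$, and the $\nu n$ residues contribute equally. In such a residue the remaining variables have the one-body factor
$$
\Gamma[(a+A+(t-1)(a+a^{-1}))Z]=\Gamma[(ta+t/a+pqa+A)Z].
$$
It has no poles near $\T$, so there are no further residues. The factors depending on $a$ alone give the coefficient in \eqref{flip}.
\end{proof}

\begin{lemma}\label{lem:string}
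Let $0\le l\le k$. The quotient $I_n(a+b+A)/\Gamma[P_lab]$ has no pole on the hypersurface $t^{l-1}ab=1$, and there it equals
$$
\Gamma[P_l(t+(a+b)A)]\,I_{n-l}(t^la+t^lb+A).
$$
\end{lemma}

\begin{proof}
The case $l=0$ is trivial. For $l\ge1$ apply \eqref{flip} with $b+A$ in place of $A$. The constant products in the first term are $p$, $q$, $pt^{1-l}$ and $qt^{1-l}$. Each has a positive exponent, so this term is holomorphic and does not contribute.

Two entries with product $pq$ cancel in $I_n$. For $l=1$ the entries $pqa$ and $b$ therefore cancel in the second term, and $b/a=a^{-2}$. This is the claim.

For $l>1$ we apply the case $l-1$ to the entries $ta,b$ of the second term. This is allowed, because the other constant products are $t^2$, $tpq$ and $t^{k+2-l}$. The result is $\Gamma[W]I_{n-l}(t^la+t^{l-1}b+t/a+pqa+A)$, where
$$
W=t-a^{-2}+b/a+(a+a^{-1})A+P_{l-1}\big(t+(ta+b)(t/a+pqa+A)\big).
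$$
Now put $b=t^{1-l}/a$. The entries $t^{l-1}b$ and $pqa$ cancel, $t/a=t^lb$, and
$$
W=P_l(t+(a+b)A)+W_0+pq\overline{W_0},\qquad W_0=tP_{l-1}(1+pqa^2). \qedhere
$$
\end{proof}

\begin{lemma}\label{lem:pairs}
Let $U_i=u_i+u_i'$, where $u_iu_i'=t^{l_i+1}$ and $0\le l_i\le k$. Put $U=\sum U_i$ and $Q=\sum P_{k-l_i}U_i$. Then $M_n$ is holomorphic at a generic list of the form $A+U$, and
\begin{equation}\label{pairs}
M_n(A+U)=\Gamma[P\ext A+QA]\,I_{m-\sum l_i}(t\overline A+U).
\end{equation}
Here $m$ is the number attached to $n$ and the whole list $A+U$.
\end{lemma}

\begin{proof}
We add one pair at a time. In \eqref{pairs} replace $A$ by $A+U'$, where $U'=u+u'$, and let $uu'\to t^{l+1}$. Lemma \ref{lem:string} applies to the entries $t/u,t/u'$ and replaces them by $u',u$. By \eqref{refl} with $W=uu'+U'A$, the pole cancels. The resulting prefactor is the required one multiplied by
$$
\Gamma[t^{l+1}P_{k-l}+tP_l]\prod_i\Gamma[(P_{k-l_i}+t^{-l}P_l)U_iU'].
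$$
The first factor is $\Gamma[tP]=1$. The argument of the $i$th factor is the sum of $t^cU_iU'$ over $-l\le c\le k-l_i-1$. The map $g\mapsto pq/g$ permutes its terms without fixed points, so this factor is 1 as well. The case of one pair shows that none of the hypersurfaces $u_iu_i'=t^{l_i+1}$ is a pole of $M_n$.
\end{proof}

\begin{lemma}\label{lem:props}
Each of the families $F_n=I_n$ and $F_n=M_n$ has the following properties.
\begin{itemize}
\item[(a)] The poles of $F_n$ lie on the hypersurfaces $a_ra_{r'}\in\Lambda_-\cup\Lambda_+$. There is no pole on $a_r^2=1$. For $r\ne r'$ there is none on $a_ra_{r'}=pq$ or $a_ra_{r'}=t^2$.
\item[(b)] $F_n(a+pq/a+A)=F_n(A)$.
\item[(c)] The quotient $F_n(a+b+A)/\Gamma(ab)$ has no pole on $ab=1$, and there it equals $\Gamma[t+(a+b)A]\,F_{n-1}(ta+tb+A)$.
\item[(d)] $F_n(a+pqa+A)=F_n(pa+qa+A+\delta a)$.
\item[(e)] $F_n(A+\delta x)=(v/x)^{\nu n}F_n(A+\delta v)$ if $x$ and $v$ have the same colour. Off the hypersurfaces in \textup{(a)}, $F_n(A+\ell\delta v)=O(C^{|\ell|})$ locally uniformly.
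\end{itemize}
\end{lemma}

\begin{proof}
For $I_n$ these follow from Lemmas \ref{lem:poles} and \ref{lem:string} and the form of the integrand.

Consider $M_n$. Properties (a) and (b) follow from Lemma \ref{lem:poles} and from Lemma \ref{lem:pairs} with $l=k$ and $l=1$. Property (d) follows from (d) for $I_m$ at the point $t/pqa$.

On $ab=1$ the quotient in (c) equals
$$
\Gamma[P\ext A+P(a+b)A+P-1]\,I_m(ta+tb+t\overline A),
$$
and $\Gamma[P-1]=\Gamma[tP-t^k]=\Gamma(t)$. On the other hand, Lemma \ref{lem:pairs} with $l=1$ gives
$$
M_{n-1}(ta+tb+A)=\Gamma[P\ext A+(P-1)(a+b)A]\,I_m(ta+tb+t\overline A).
$$
This proves (c).

Since $\ext(\delta v)=-(p+q)\delta v^2$ and $\Gamma[\delta^2g]=1$, we have
\begin{equation}\label{mono}
\Gamma[P\ext(A+\ell\delta v)]=\Gamma[P\ext A]\;\Gamma[\delta P(vA-(p+q)v^2)]^\ell .
\end{equation}
By \eqref{count}, the last factor is the $\ell$th power of a monomial in $v$ of degree $-\nu kN+\nu d$. The term $\delta t/pqv$ in $I_m$ contributes the degree $\nu m$. The total is $-\nu n$, and (e) follows.
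\end{proof}

\section{Proof of the general transformation}

The induction starts from the following statement, which is proved in Appendix~\ref{app:van}.

\begin{theorem}\label{th:van}
If $n<0$, then $M_n(A)=0$ for all lists $A$ balanced for $n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $n\ge0$, and suppose that $M_{n-1}=\gamma I_{n-1}$ on all balanced lists for some constant $\gamma$. For $n=0$ this holds with $\gamma=0$ by Theorem \ref{th:van}. Let $D$ be the restriction of $M_n-\gamma I_n$ to balanced lists. Relations (b), (c) and (d) of Lemma \ref{lem:props} respect the balancing conditions.

\emph{Step 1. A difference equation.} By (c) and the hypothesis, $D$ has no pole on $a_ra_{r'}=1$ if there are at least six entries. So $D$ is holomorphic at a generic balanced list $x+pqx+x^{-1}+A$, whose constant products are $1$ and $pq$. By (b) and (d),
$$
D(x+A)=D(x+pqx+x^{-1}+A)=D(px+qx+x^{-1}+A+\delta x).
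$$
Now replace $A$ by $q/x+A$, where the new $A$ has at least four entries. The constant products are among $p,q,q^2,pq$, so both ends remain holomorphic. The entries $px$ and $q/x$ cancel, and we get
$$
D(x+q/x+A)=D(qx+x^{-1}+A+\delta x).
$$
Fix a generic $A$ for which these lists are balanced, and fix $v\in X$. For $x$ of the colour of $v$ put $\varphi_\ell(x)=D(x+q/x+A+\ell\delta v)$. By (e), $\varphi_\ell(qx)=(x/v)^{\nu n}\varphi_{\ell-1}(x)$. Hence
\begin{equation}\label{iter}
\varphi_\ell(q^jx)=\big(q^{j(j-1)/2}(x/v)^j\big)^{\nu n}\varphi_{\ell-j}(x),\qquad j,\ell\in\Z .
\end{equation}

\emph{Step 2. The functions $\varphi_\ell$ have no poles.} By \eqref{iter}, the union of their sets of poles is invariant under multiplication by $q^{\pm1}$. So it suffices to find, in each orbit $xq^\Z$, a point at which (a) allows no pole. The products that depend on $x$ are $xa_r$, $qa_r/x$, $x^2$ and $q^2/x^2$. Since $A$ is generic, at most one of the elements $xa_r$, $qa_r/x$, $x^2$ lies in $\Lambda$. If there is one, let $\alpha,\beta$ be its exponents. Moving along the orbit changes only $\beta$.

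If the element is $xa_r$ or $qa_r/x$, we make $\beta>0$ when $\alpha\le0$, and $\beta\le0$ when $\alpha>0$. It then lies outside $\Lambda_-\cup\Lambda_+$.

If it is $x^2$, we make $\beta\le0$ when $\alpha>0$, and $\beta\ge2$ when $\alpha<0$. Then both $x^2$ and $q^2/x^2$ lie outside $\Lambda_-\cup\Lambda_+$. When $\alpha=0$, we can make $x^2=1$ or $x^2=q$, and neither is a pole.

\emph{Step 3. The case $n\ge1$.} Let $A^{(r)}$ be the list $A$ with $a_r$ replaced by $a_r/p$. It is a generic balanced list. One of the points $x=a_r/p$, $x=pq/a_r$ has the colour of $v$. At that point (b) gives
\begin{equation}\label{spec}
\varphi_\ell(x)=D(A^{(r)}+\ell\delta v).
\end{equation}
By (e), we have $|\varphi_\ell|\le C^{1+|\ell|}$ on a generic circle $|x|=R$. If $n\ge1$, then \eqref{iter} shows that the maximum of $|\varphi_0|$ on $|x|=q^jR$ tends to zero as $j\to\pm\infty$. By the maximum principle $\varphi_0=0$, and so $D=0$.

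\emph{Step 4. The case $n=0$.} Now $D=M_0$. The same estimate shows that $\varphi_0$ is a Laurent polynomial, and $\varphi_\ell(x)=\varphi_0(q^{-\ell}x)$. By \eqref{spec}, for a generic balanced list $B$ the sequence $\ell\mapsto D(B+\ell\delta v)$ is a finite linear combination of the sequences $q^{j\ell}$, $j\in\Z$. By symmetry it is also a finite combination of the sequences $p^{j\ell}$. Hence it is constant, and $D$ does not depend on $V$.

It follows that $\varphi_0(qx)=\varphi_0(x)$, so $\varphi_0$ is constant. By \eqref{spec}, $D(A^{(r)})$ does not depend on $r$. Thus $D$ is invariant under $(a_r,a_{r'})\mapsto(\lambda a_r,a_{r'}/\lambda)$ for $\lambda=p$, and by symmetry for $\lambda=q$. Since $p^\Z q^\Z$ is dense in the positive reals, $D$ is constant for each $N$. By (b) the constant does not depend on $N$.

Call this constant $\gamma$. Then $M_0=\gamma I_0$, and Step 3 gives $M_n=\gamma I_n$ for all $n$ by induction.

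\emph{Step 5. The constant.} Take $N=2$, $n=m=k-d/2$ and $V=0$, and give all four entries the value $t^{1/2}$. This list is balanced, and $t\overline A=A$. The factor $\Gamma[P\ext A]$ is positive, and its square is 1 by \eqref{refl}. So $M_n(A)=I_n(A)$. The integrand is nonnegative on $\T^n$, because its nonconstant factors come in complex conjugate pairs. Hence $I_n(A)>0$ and $\gamma=1$.
\end{proof}

\section{Derivation of the $A_n$ and $C_n$ formulas}\label{sec:spec}

Theorem \ref{th:main} and Lemma \ref{lem:pairs} give, for a list $A+U$ balanced for $n$,
\begin{equation}\label{gen}
I_n(A+U)=\Gamma[P\ext A+QA]\,I_{m}(t\overline A+U),\qquad m=kN-d-n-\sum l_i .
\end{equation}
Here $2N$ counts the entries of $A+U$, and $m$ now denotes the reduced dimension. We may fix some entries at values of modulus less than 1, or at the values $1$ and $-1$, each taken at most once. If at least three entries of $A$ are left unspecialized, both integrals remain holomorphic at generic points in all the uses made below, by Lemma \ref{lem:poles}.

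Put $\sigma=t^{1/2}$ and $\rho=\sigma^{k+1}=(pq)^{1/2}$. Let $\Omega$ be the formal sum of the eight numbers $\pm1,\pm p^{1/2},\pm q^{1/2},\pm\rho$. The duplication formula reads $\Gamma[x\Omega]=\Gamma(x^2)$. The map $u\mapsto\rho/u$ splits $\Omega$ into four pairs.

\begin{proof}[Proof of Theorem \ref{th:c}]
For $\epsilon=0$ this is case $(C)$ of Theorem \ref{th:main}. For $\epsilon=1$ and $k=2K+1$, take $U=\sigma\Omega$ in \eqref{gen}. It consists of four pairs with $l_i=K+1$. We have $\Gamma[UZ]=\prod_i\Gamma(tz_i^{\pm2})$ and $\Gamma[QA]=\prod_{c=0}^{K-1}\prod_r\Gamma(t^{2c+1}a_r^2)$, as required.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:ad} and \ref{th:as}]
Give the $a_r$ the colour $-1$ and the $b_r$ the colour 1, and let $A=\sum a_r+\sum b_r$. For Theorem \ref{th:ad} take case $(A)$ and $U=0$.

For Theorem \ref{th:as}, a common rescaling of the integration variables on both sides reduces the statement to $s=t$. Take case $(A')$ with $k=2K+1$. Let $U$ consist of $\epsilon_1$ copies of $\sigma\Omega$ of colour $-1$ and $\epsilon_2$ copies of colour 1. It splits into pairs with product $t^{K+2}$ in $G$: we pair equal colours if $K$ is odd, and opposite colours if $K$ is even. Thus $l_i=K+1$ and $Q=P_KU$.

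In both situations the dimension $m$, the balancing condition and the prefactor $\mathcal M$ of \eqref{gen} are those of the theorem. It remains to fix the product of the variables.

Let $v$ have value $-1$ and colour 1, so that $\Gamma[\delta vZ]=z_1\cdots z_n$. Apply \eqref{gen} to $A+\ell\delta v$. In case $(A)$ we also invert the variables on the right, since there $t/a_r$ has colour 1. By \eqref{mono} we get
\begin{equation}\label{fourier}
I_n^{\ell}=\mathcal M\lambda^\ell I_m^{\ell},\qquad
\lambda=t^{km}\,\Gamma[\delta(PA+Q)v-\delta P(p+q)v^2].
\end{equation}
Here $I_n^\ell$ and $I_m^\ell$ are the two integrals with the $\ell$th power of the product of their variables inserted. In case $(A)$,
$$
\lambda=t^{km-Nk(k-1)/2}\prod_r a_r^{-k}=\zeta/\zeta'.
$$
In case $(A')$,
$$
\lambda=\frac{(pq)^K\,t^{km+2K^2-N_1K(K+1)-N_2K^2}}{\prod_r a_r^{K+1}\prod_r b_r^K}
\prod_{c=0}^{K-1}t^{-(8c+4K+8)\epsilon_{c+1}} .
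$$
The balancing condition and the formula for $n+m$ reduce this to $t^{(N_1+m-n)/2}/\prod a_r$, which is again $\zeta/\zeta'$.

Put $S_n^+(\zeta)=\sum_{\ell\ge0}I_n^\ell\zeta^{-\ell}$ and $S_n^-(\zeta)=\sum_{\ell<0}I_n^\ell\zeta^{-\ell}$. These are integrals with one more denominator, $1-(z_1\cdots z_n/\zeta)^{\pm1}$. By Lemma \ref{lem:mer} they are meromorphic in all variables, and their new polar hypersurfaces depend on $\zeta$. For generic balanced parameters they are holomorphic at $\zeta=\infty$ and $\zeta=0$, respectively, and are given there by the same series. So \eqref{fourier} implies $S_n^\pm(\zeta)=\mathcal MS_m^\pm(\zeta')$.

By Fourier inversion for parameters inside the unit disk, $S_n^++S_n^-$ equals $\kappa\Gamma(t)J_n$ in case $(A)$ and $\kappa J_n'$ in case $(A')$. This holds for $n\le0$ too, when both sides vanish. Both theorems follow.
\end{proof}

\section{Some other integrals}

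We turn to the orthogonal groups. For $L\ge1$ put $n=\lfloor L/2\rfloor$. Let $Z_L=Z$ for even $L$ and $Z_L=Z+1$ for odd $L$. For $A=a_1+\dots+a_{N_1}$, in the notation of case $(C)$, define
$$
O_L(A)=\frac{\kappa^n}{2^{L-n-1}n!}\int_{\T^n}\Gamma[tR(Z_L)-\ext Z_L+n+AZ_L]\,d\mu .
$$

\begin{theorem}\label{th:o}
Let $t=\sigma^2$, $t^{k+1}=pq$, $N_1\ge3$ and $L,L'\ge1$. Assume one of the following:
\begin{itemize}
\item[(i)] $R=S^2$, $L+L'=k(N_1+4)$, $\Theta=P$;
\item[(ii)] $R=\ext$, $k$ is odd, $L+L'=kN_1+4$, $\Theta=1+t^2+\dots+t^{k-1}$.
\end{itemize}
If $\prod_ra_r=\sigma^{N_1+L'-L}$, then $O_L(A)=\Gamma[P\ext A+\Theta\,\psi A]\,O_{L'}(t\overline A)$.
\end{theorem}

\begin{proof}
Put $U=\Omega+\sigma\Omega$ and $c=\Gamma(t)$ in (i). Put $U=\Omega$ and $c=1$ in (ii). Let $U^*$ be $U$ with the entry 1 replaced by $t$. The duplication formula gives
$$
O_{2n}(A)=2I_n(A+U),\qquad O_{2n+1}(A)=c\,\Gamma[A]\,I_n(A+U^*).
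$$
Let $u$ run through $\Omega$. For odd $k$ we pair $u$ with $\rho/u$, and $\sigma u$ with $\sigma\rho/u$. For even $k$ we pair $u$ with $\sigma\rho/u$. In (i) this gives $\sum l_i=4k$ and $Q=(1+\sigma+\dots+\sigma^{k-1})\Omega$. In (ii) it gives $\sum l_i=2k-2$ and $Q=P_{(k+1)/2}\Omega$. In both, $\Gamma[xQ]=\Gamma[x^2\Theta]$.

Passing from $U$ to $U^*$ raises one $l_i$ by 1 and replaces $Q$ by $Q-1-t^k$. Also $\Gamma[-t^kA]=\Gamma[t\overline A]$. So for even $N_1$ the claim is \eqref{gen}.

For odd $N_1$ we delete the entry $\rho$, which does not change the integrand. We then move its partner from $U$ or $U^*$ to $A$ and apply \eqref{gen}.

If $k$ is even, the partner is $\sigma=t/\sigma$, and $Q$ loses the summand $\sigma P$. The coefficient of $A$ in the prefactor is therefore unchanged. The new constant factor is 1, because $\Gamma[\sigma Q-tP]=\Gamma[\sigma+\sigma t^k]=1$.

If $k$ is odd, then $L+L'$ is odd. The claim is symmetric in its two sides, so we may take $L$ even. The partner is 1, it becomes $t$ on the right, and $Q$ loses the summand $1+tP$. The coefficient of $A$ becomes $Q-t^k$, which supplies the factor $\Gamma[t\overline A]$. The new constant factor is
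$$
\Gamma[Q-1-tP]=\lim_{x\to1}\frac{\Gamma[x^2\Theta]}{\Gamma(x)}=\tfrac12\Gamma[\Theta-1]=\frac c2,
$$
as required.
\end{proof}

The lists of \cite{sv1,sv2} also contain conjectures with two interacting tensor fields, beginning with Brodie's duality \cite{bro}. They are not settled here. For them the analogs of $\Lambda_-$ and $\Lambda_+$ overlap in general, so Step 2 of our proof would need finer information on the poles.

\appendix

\section{Meromorphic continuation}\label{app:mer}

A \emph{relation} among vectors $\alpha_l$ is a nonempty collection of them, with repetitions allowed, whose sum is zero. It is \emph{minimal} if it contains no smaller relation.

\begin{lemma}\label{lem:mer}
Let $\alpha_1,\dots,\alpha_L\in\Z^n\setminus\{0\}$. Let $H(z)$ be holomorphic on $(\C^*)^n$; it may depend holomorphically on the $c_l$ and on other parameters. The integral
\begin{equation}\label{ct}
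\int_{\T^n}\frac{H(z)\,d\mu}{\prod_l(c_lz^{\alpha_l};p,q)_\infty}
\end{equation}
extends meromorphically from $|c_l|<1$ to all $c_l$, jointly in $p,q$ and the parameters. Its poles lie on the hypersurfaces $p^iq^j\prod c_l=1$, where $i,j\ge0$ and the product is over a minimal relation. Off these hypersurfaces, the integral with $z^\beta H$ in place of $H$ is $O(C^{|\beta|})$ locally uniformly.

If each $\alpha_l$ has the form $\pm e_i$, $\pm2e_i$ or $\pm e_i\pm e_j$, then a minimal relation contains either no vectors $\pm e_i$ or exactly two.
\end{lemma}

\begin{proof}
Fix $R>1$ and consider $|c_l|<R$. A set of vectors $\alpha_l$ without relations lies in an open half-space. For each such set choose a torus $|z_i|=r_i$ on which $|z^{\alpha_l}|<1/R$ for all its members. These finitely many tori and $\T^n$ lie in a compact polyannulus. All but finitely many factors $1-p^iq^jc_lz^{\alpha_l}$ have no zeros there, and we absorb them into $H$.

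Suppose that the exponents of the remaining factors $1-g_h$ admit a relation. Take a minimal one. The product $g=\prod g_h$ over it does not depend on $z$, and $1-g$ is a polynomial combination of the $1-g_h$. So our integral is $(1-g)^{-1}$ times a sum of integrals with fewer factors in the denominator.

Repeating this, we reach integrals whose exponents admit no relation. In each of them, for $|c_l|<1$, we move $\T^n$ to the chosen torus, linearly in $\log|z_i|$. No pole is crossed, and the new integral is holomorphic for $|c_l|<R$. This also gives the estimate.

For the last claim, match each summand $e_i$ occurring in the vectors of the relation with a summand $-e_i$. Starting from a vector $\pm e_i$ and following the matching, we end at another such vector. The vectors visited form a relation.
\end{proof}

\section{Proof of the vanishing theorem}\label{app:van}

Let $n<0$ and $m=kN-d-n$. We work with $m$ variables $z_i$. Put $\zeta=z_1\cdots z_m$ in cases $(A)$, $(A')$, and $\zeta=1$ in case $(C)$.

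Write the entries of $t\overline A$ as $b_1/p,b_2,\dots,b_{2N}$, where $b_1$ has the colour of the $z_i$. Then $\prod b_r=p\,t^{N+n-m}$, and we may take the $b_r$ generic subject to this. Put $B=\sum b_r$ and $\Delta=\Delta(z;B)$. We must show that the continued integral of $\zeta^\ell\Delta/\theta[b_1Z/p]$ is zero for every $\ell\in\Z$.

\emph{Step 1. A functional invariant under shifts.} Let $\mathcal F$ be the space of integrands of the form \eqref{ct} in which each pair $(c_l,\alpha_l)$ is of one of two kinds:
\begin{itemize}
\item $\alpha_l=\pm e_i$ and $c_l\in b_rp^\Z$ for some $r$;
\item $\alpha_l$ is a root of $C_m$ and $c_l=p^\xi q^\eta$ with rational $\xi,\eta$, where $\eta\ge0$ for positive roots and $\eta>0$ for negative roots.
\end{itemize}
Such a point $(c_l)$ lies on none of the hypersurfaces of Lemma \ref{lem:mer}. Indeed, a minimal relation either produces a generic factor $b_rb_{r'}$, or consists of roots and then contains a negative one.

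So continuation of \eqref{ct} assigns a number $\langle\Phi\rangle$ to each representation of $\Phi\in\mathcal F$. This number is unchanged if a factor $(cz^\alpha;p,q)_\infty$ of either kind is added to both numerator and denominator. It is also unchanged under $z_i\to p^{\pm1}z_i$. Both statements are clear for small $c,c_l$, and they persist under continuation. Thus $\langle\cdot\rangle$ is a well-defined linear functional on $\mathcal F$, invariant under $p$-shifts.

The space $\mathcal F$ is closed under division by $\theta(p^\xi q^\eta z^\alpha)$ for any root $\alpha$ and rational $\xi,\eta$. To see this, note that up to a monomial we may take $\alpha$ positive and $0\le\eta<1$.

\emph{Step 2. An auxiliary function.} For $w,Y\in X$ put $B'=B+(t-1)Z+(p-1)Y$ and
$$
f(w)=\frac{\theta[B'w]}{\theta[B'/pw]}\cdot
\frac{\theta(1/pw^2,\,t/pw^2)}{\theta(pw^2,\,tpw^2)} .
$$
Clearly $f(w)f(1/pw)=1$. The product of the values of the elements of $B'$, with their multiplicities, is $\Pi=p^2(pq)^Nt^{-d}$.

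Under $w\to qw$ the first fraction is multiplied by $((pq)^N/\Pi)^\nu=(t^d/p^2)^\nu$. The quotient $\theta(c/pw^2)/\theta(cpw^2)$ is multiplied by $c^4/q^2$ if $cw^2$ has colour 0. Hence $f(qw)=f(w)$ in cases $(A')$ and $(C)$, and $f(qw)=p^{-2}f(w)$ in case $(A)$. Under $Y\to qY$, the function $f$ gains a factor $p^{-1}$ if $Yw$ has colour 0, and a factor $p$ if $Y/w$ has colour 0.

In case $(C)$ we also have
\begin{equation}\label{minus}
f(w)=-1\qquad\text{if } pw^2\in q^\Z .
\end{equation}
By periodicity it suffices to take $pw^2=1$ or $pw^2=1/q$. Note that $\theta(1/pw^2)/\theta(pw^2)=-1/pw^2$. This settles the first case. In the second, $\theta(bw)/\theta(b/pw)=-bw$, and so $f(w)=\Pi(pq)^{-N}\cdot(-q)\cdot q/t^2=-1$.

\emph{Step 3. An elliptic function.} Let $y$ be a variable of the colour of the $z_i$. Put $w_j=t^jy$ and $Y=w_k$. For $0\le j\le k$ define
$$
T_j(y)=\mu_j(y)\,\theta[(Y-w_j-t^kw_j)Z]\;
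\frac{\prod_{0\le i<j}\theta[B/pw_i]\prod_{j\le i<k}\theta[Bw_i]}
{\prod_{0\le i\le k,\ i\ne j}\theta(t^{i-j},\,t^kw_iw_j)} .
$$
Here $\mu_0=1$, and the other $\mu_j$ are monomials in $y$ chosen so that
\begin{equation}\label{ratio}
T_j(y)/T_{j+1}(y)=f(w_j).
\end{equation}
Such a choice is possible. With $w=w_j$, the factors containing $B$ or $Z$ agree on the two sides, by $\theta(g)=\theta(q/g)$. The denominators contribute
$$
\frac{\theta(t^{-j-1},\,pqYw,\,t^kw^2)}{\theta(t^{k-j},\,Yw,\,pqtw^2)},
$$
which equals the rest of $f(w)$ up to a monomial.

Let $\eta_j=\pm1$ be the colour of $w_j$ in cases $(A)$, $(A')$, and let $\eta_j=0$ in case $(C)$. By Step 2, the shift $y\to qy$ multiplies $f(w_j)$ by $p^{-\eta_j}$. Put $\zeta_0=\zeta$ and $\zeta_{j+1}=p^{-\eta_j}\zeta_j$. Counting the theta factors of $T_0$ with the help of \eqref{count}, we find
$$
T_j(qy)=c\,y^{-\nu n}\zeta_j^{-1}\,T_j(y),
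$$
where $c$ is independent of $j$, $y$ and $z$.

For $s\in\C^*$ put $s'=cp(-s)^{\nu n}/b_1$ and
$$
\phi_j(y)=\frac{\theta(sy)^{-\nu n}\,\theta(s'y/\zeta_j)}{\theta(py/b_1)} .
$$
Colours are ignored in this formula. Each $T_j\phi_j$ is invariant under $y\to qy$. Therefore, for generic $z$, the residues of $\Delta\sum_jT_j\phi_j\,dy/y$ on $\C^*/q^\Z$ add up to zero. Since $n<0$, the factor $\theta(sy)^{-\nu n}$ has no poles. The poles are simple and of three kinds, which we treat in turn.

\emph{Step 4. The poles from $\theta(t^kw_jw_{j'})$ cancel.} They occur only in cases $(A')$ and $(C)$. Let $j<j'$ and $h=j+j'$, and let $y$ tend to a point with $t^{k+h}y^2\in q^\Z$. In case $(A')$ the colours force $h$ to be even, so $\phi_j=\phi_{j'}$ in both cases. By \eqref{ratio}, it suffices to show that $\prod_{j\le i<j'}f(w_i)\to-1$.

For these $i$ we have $i<h\le i+k$. Hence $\theta(Yw_i)$ and $\theta(pYw_i)$ do not vanish at the limit point. So $f(w)$ is $\theta(t/pw^2)/\theta(tpw^2)$ times a function of $(w,Y)$ that is holomorphic and nonzero near the limit of $(w_i,Y)$.

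Pair $i$ with $i'=h-1-i$, so that $pw_iw_{i'}\in q^\Z$ at the limit point. If $|i-i'|\ge2$, both factors are regular and their product tends to 1. If $h$ is odd, the remaining factor tends to $-1$ by \eqref{minus}.

If $h$ is even, the remaining pair is $i=h/2-1$, $i'=i+1$. Then $f$ has a simple pole at the limit $w_*$ of $w_i$, and the position of this pole does not depend on $Y$. By Step 2, $f(w_{i+1})=1/f(w_*^2/w_i)$. So the product of this pair tends to $-1$.

\emph{Step 5. The poles depending on $z$ give total differences.} Let $0\le j<k$, and let $u=z_i^{\pm1}$ have the colour of $w=w_j$. The term $T_j$ has a pole at $w=u$. Since $t^kw_{j+1}=pqw$, the term $T_{j+1}$ has a pole at $w=u/p$. Modulo $q^\Z$, these are all the poles that depend on $z$. Let $\Phi$ and $\Psi$ be the corresponding residues of $\Delta T_j\phi_j\,dy/y$ and $\Delta T_{j+1}\phi_{j+1}\,dy/y$. We claim that
\begin{equation}\label{tele}
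\Psi|_{u\to pu}=-\Phi .
\end{equation}

The shift $u\to pu$ turns $\zeta_{j+1}$ into $\zeta_j$, and hence $\phi_{j+1}$ into $\phi_j$. With $B_1=B+(t-1)(Z-u-u^{-1})$ we have
$$
\frac{\Delta|_{u\to pu}}{\Delta}=\frac{\theta[B_1u]}{\theta[B_1/pu]}\cdot
\frac{\theta(1/pu^2,\,1/p^2u^2)}{\theta(u^2,\,pu^2)} .
$$
Consider the quotient of $(\Delta T_{j+1})|_{u\to pu}$ by $\Delta T_j$. By \eqref{ratio}, the factors containing $B_1$ cancel as $w\to u$. What remains is
$$
\frac{\theta(1/pu^2,1/p^2u^2)}{\theta(u^2,pu^2)}\,
\frac{\theta[(Y-tw-pqw)(pu+1/pu)]}{\theta[(Y-w-t^kw)(u+1/u)]}\,
\frac{\theta(Yw,Y/w,pw^2,tpw^2)}{\theta(pYw,Y/pw,1/pw^2,t/pw^2)} .
$$
Now use $\theta(1/p^2u^2)=\theta(p^2qu^2)$, $\theta(t^k)=\theta(t/p)$ and $\theta(t^ku^2)=\theta(t/pu^2)$. As $w\to u$, everything cancels except $\theta(w/u)/\theta(qw/u)$, which tends to $-1$. This proves \eqref{tele}.

We check that $\Phi\in\mathcal F$. By the end of Step 1, only the denominator $\theta(py/b_1)$ needs attention. For $j\ge1$ it cancels against the factor $\theta(b_1/py)$ of $T_j$. For $j=0$ we have $y=u$, and $\Gamma(b_1/u)/\theta(b_1/pu)=\Gamma(b_1/pu)$ is of the allowed form. Therefore $\langle\Phi+\Psi\rangle=0$.

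\emph{Step 6. The pole at $y=b_1/p$.} For $j\ge1$ the function $T_j$ vanishes at this point, so only $T_0$ contributes. For generic $s$ its residue is a nonzero constant times $\theta(s'b_1/p\zeta)\Delta/\theta[b_1Z/p]$. Applying the functional to the sum of all residues, we obtain
$$
\big\langle\,\theta(s'b_1/p\zeta)\,\Delta/\theta[b_1Z/p]\,\big\rangle=0
$$
for generic $s'$, and hence for all $s'\in\C^*$. Every Laurent coefficient of $\theta$ is nonzero. The coefficient of $(s')^{-\ell}$ therefore gives $\langle\zeta^\ell\Delta/\theta[b_1Z/p]\rangle=0$. This proves Theorem \ref{th:van}. \qed

\end{document}
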